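# Breaking the 1/3 barrier for the Schrödinger maximal function on the circle

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that solutions of the Schrödinger equation on the circle converge almost everywhere to their initial data in $H^s$ for every $s>3/10$. The best previous condition was $s>1/3$. We also prove the sharp $L^p$ maximal estimate for $p\ge5$, up to $N^\varepsilon$, and determine the maximal dimension of divergence sets for $1/3\le s\le1/2$. In contrast, the threshold is exactly $1/3$ when the circle carries an irrational magnetic flux.

## 1. Introduction

Write $\mathbb T=\mathbb R/\mathbb Z$ and $e(x)=e^{2\pi ix}$, and let $\|x\|$ be the distance from $x$ to $\mathbb Z$. The periodic Schrödinger evolution of $f$ is
$$u_f(x,t)=\lim_{M\to\infty}\sum_{|k|\le M}\widehat f(k)\,e(kx+k^2t).$$
Carleson's problem asks for which $s$ every $f\in H^s(\mathbb T)$ satisfies $u_f(x,t)\to f(x)$ almost everywhere as $t\to0$. Let $\mathfrak d(s)$ be the supremum, over $f\in H^s(\mathbb T)$, of the Hausdorff dimension of the set where this convergence fails.

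### Previous results

* Moyua and Vega [MV] proved in 2008 that $s>1/3$ is sufficient and $s\ge1/4$ is necessary. Their argument uses Bourgain's $L^6$ Strichartz estimate [B1]. It gives the sharp $L^p$ maximal estimate for $p\ge6$. The conjectured range is $p\ge4$.
* On $\mathbb T^d$ the condition $s>d/(d+2)$ is sufficient [CLS]. Cen, Gao and Zhang [CGZ] and Gottlieb Fenves and Tan [GT] showed in 2026 that this threshold is sharp for every $d\ge2$. Whether it is sharp for $d=1$ is left open in [GT, §4].
* Demeter [D] proved the conjectured level set bound $N^{1+\varepsilon}\lambda^{-4}$, in the notation of Theorem 1, for $\lambda\ge N^{7/20}$. He suggested an extension to $\lambda\ge N^{1/3}$, conditional on a counting problem.
* Eceizabarrena and Lucà [EL] proved that $\mathfrak d(s)\ge2-4s$ on $[1/4,1/2]$ and $\mathfrak d(s)\le3-6s$ on $[1/3,1/2]$. They conjectured that the lower bound is sharp. Their conjecture is false in every dimension $d\ge2$ [GT].

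### New results

**Theorem 1.** Let $N\ge3$ and $u(x,t)=\sum_{|k|\le N}a_ke(kx+k^2t)$, with $\sum|a_k|^2=1$. Put $u^*(x)=\sup_t|u(x,t)|$. For all $\varepsilon,\lambda>0$, every $1/N$-separated subset of $\{u^*>\lambda\}$ has
$$O_\varepsilon\big(N^\varepsilon(N^2\lambda^{-4}+N^4\lambda^{-10})\big)$$
points. Consequently
$$|\{u^*>\lambda\}|\lesssim_\varepsilon N^\varepsilon\Big(\frac N{\lambda^4}+\frac{N^3}{\lambda^{10}}\Big),\qquad \|u^*\|_{L^p(\mathbb T)}\lesssim_\varepsilon N^{\frac12-\frac1p+\varepsilon}\quad(p\ge5).$$

Constant coefficients show that the exponent $1/2-1/p$ is sharp. The level set bound proves Demeter's conjecture for $\lambda\ge N^{1/3}$.

**Theorem 2.** If $s>3/10$ and $f\in H^s(\mathbb T)$, then $u_f(x,t)\to f(x)$ almost everywhere as $t\to0$. Moreover,
$$\mathfrak d(s)=2-4s\quad\text{for }\tfrac13\le s\le\tfrac12,\qquad \mathfrak d(s)\le4-10s\quad\text{for }\tfrac3{10}<s\le\tfrac13.$$

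So the circle is the only standard torus whose threshold is not $d/(d+2)$, and the Eceizabarrena–Lucà conjecture holds on it for $s\ge1/3$. We do not reach the conjectured threshold $1/4$. Almost everywhere convergence for $1/4\le s\le3/10$ remains open.

The improvement depends on the arithmetic of the frequencies. For $\theta\in\mathbb R$, the evolution with magnetic flux $\theta$ is
$$u_f^\theta(x,t)=\sum_k\widehat f(k)\,e\big(kx+(k+\theta)^2t\big).$$

**Theorem 3.** If $\theta$ is rational, almost everywhere convergence of $u_f^\theta$ holds on $H^s$ for $s>3/10$. If $\theta$ is irrational, it holds for $s>1/3$ and fails for $s<1/3$.

Fu, Ren and Wang [FRW] showed earlier that $1/3$ cannot be improved over the class of general uniformly convex sequences.

### Method and credit

One step of our proof resembles the argument by which Bourgain broke the $1/2$ barrier in $\mathbb R^n$ [B2, §§2–3], which builds on Bourgain–Guth [BG]. There one descends to the first scale at which the contributing frequency caps are transversal, rescales, and exploits transversality.

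Here the analogues of the caps are the denominators of the major arcs that meet at a point. Descending means passing to a common divisor, and transversality means that the quotients are nearly coprime. Theorem 3 uses the other idea of [B2], in §4: a lattice pattern drifts in a badly approximable way and sweeps out all of space.

The reduction to a graph of major arcs follows Demeter [D]. Our choice of the common divisor is modelled on the spread families of [ALWZ]. The congruence count in Lemma 5 was studied for prime moduli by Banks and Shparlinski [BS].

## 2. Preliminaries

We write $A\lessapprox B$ if $A\lesssim_\varepsilon N^\varepsilon B$ for every $\varepsilon>0$, and $A\approx B$ if both $A\lessapprox B$ and $B\lessapprox A$. We use three standard facts.

* **Divisor bound.** A positive integer of size $N^{O(1)}$ has $\lessapprox1$ divisors.
* **Large sieve.** If $\theta_1,\dots,\theta_J\in\mathbb T$ are $\delta$-separated, then $\sum_{|k|\le K}|\sum_je(k\theta_j)|^2\lesssim(K+\delta^{-1})J$.
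* **Fejér majorant.** For $H\ge1$ there are $\gamma_l=\gamma_{-l}\in[0,1]$ such that, for all $\theta$,
$$\mathbf 1_{\|\theta\|\le1/H}\lesssim\frac1H\sum_{|l|\le H}\gamma_le(l\theta).\tag{1}$$

**Lemma 4 (regularization).** Let $A$ be a nonempty set with $|A|\le N^{O(1)}$, and let $\pi_1,\dots,\pi_k$ be maps on $A$, where $k=O(1)$. There are $A'\subset A$ with $|A'|\gtrapprox|A|$, and numbers $f_1,\dots,f_k$, with the following property. Every fibre of $\pi_i$ that meets $A'$ has size $\approx f_i$, both in $A$ and in $A'$.

*Proof.* By dyadic pigeonholing, there are $f_i$ and a set $A_1$ with $|A_1|\gtrapprox|A|$ such that the $\pi_i$-fibre in $A$ of each element of $A_1$ has size in $[f_i,2f_i)$. For each $i$ there are at most $|A|/f_i$ such fibres. Repeatedly delete from $A_1$ any nonempty fibre with fewer than $f_i|A_1|/(2k|A|)$ remaining elements. At most half of $A_1$ is deleted. ∎

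**Lemma 5.** Let $1\le d\le M\le N$ with $d$ an integer, and let $1\le L\le N$. Let $S\subset[1,M]\cap\mathbb Z$, and let $B\subset(\mathbb Z/d\mathbb Z)^\times$ have $h\ge1$ elements. Then
$$\#\{(v,b)\in S\times B:\|vb/d\|\le1/L\}\lessapprox\frac{|S|h}L+\Big(\frac{M|S|hF}L\Big)^{1/2},$$
where
$$F=1+\Big(\frac hL\Big)^{1/2}+\frac{Lh}d+\Big(\frac{Lh^2}d\Big)^{1/3}.\tag{2}$$

*Proof.* For $U\ge1$ put
$$\mathcal E(U)=\#\{(l,l',b,b'):1\le l,l'\le U,\ b,b'\in B,\ lb\equiv l'b'\bmod d\},\qquad\psi(U)=\frac{\mathcal E(U)}{Uh}.$$
Apply (1) with $H=L$. The term $l=0$ contributes $|S|h/L$. The other terms contribute
$$\lesssim\frac1L\sum_{v\in S}\Big|\sum_{1\le l\le L}\sum_{b\in B}\gamma_le(vlb/d)\Big|\lesssim\frac1L\big(|S|M\mathcal E(L)\big)^{1/2},$$
by Cauchy–Schwarz and Parseval's identity modulo $d$. So it suffices to prove $\psi(L)\lessapprox F$.

We first claim that
$$\psi(V)\lesssim\frac{hV}d+\psi(U)+\frac hU\qquad(1\le U\le V).\tag{3}$$
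For fixed $b,b'$, the solutions $(l,l')\in\mathbb Z^2$ form a lattice of covolume $d$. If its points in $[1,V]^2$ span $\mathbb R^2$, there are $O(V^2/d)$ of them: triangulate their convex hull with the origin. Otherwise, any such points are the first few multiples of a single vector $\omega$. Their number is then
$$\lfloor V/|\omega|_\infty\rfloor\le(V/U)\big(\lfloor U/|\omega|_\infty\rfloor+1\big).$$
Summing over $b,b'$ gives $\mathcal E(V)\lesssim h^2V^2/d+(V/U)(\mathcal E(U)+h^2)$, which is (3).

Next we claim that
$$\psi(U)^2\lessapprox\psi(U^2)\qquad(1\le U\le N).\tag{4}$$
By Cauchy–Schwarz, $\mathcal E(U)^2/h$ is at most the number of solutions of
$$l_1b\equiv l_2b_0,\qquad l_3b'\equiv l_4b_0\pmod d$$
with $1\le l_i\le U$ and $b,b',b_0\in B$. Let $g=\gcd(l_2,l_4,d)$. Given the other variables, $b_0$ has at most $g$ possible values. Label them by integers $j\in[1,g]$. Then
$$(jl_1l_4/g)\,b\equiv(jl_2l_3/g)\,b'\pmod d$$
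is a solution counted by $\mathcal E(U^2)$. Since $g\mid d$, the divisor bound shows that each such solution arises $\lessapprox1$ times. This proves (4).

Combining (4) with (3) for $V=U^2$ gives
$$\psi(U)\lessapprox1+U(h/d)^{1/2}+(h/U)^{1/2}.\tag{5}$$
Put $U_0=(hd)^{1/4}$. If $L\le U_0$, then $L(h/d)^{1/2}\le(Lh^2/d)^{1/3}$, so (5) gives $\psi(L)\lessapprox F$. If $L>U_0$, use (3) with $(U,V)=(U_0,L)$ and (5) at $U_0$. The bound follows because
$$U_0(h/d)^{1/2}=h/U_0\le(Lh^2/d)^{1/3}.\qquad∎$$

## 3. Counting major-arc pairs

Let $N,Q\ge1$ be real. Call a pair $z=(x,t)$, $z'=(x',t')$ in $\mathbb T^2$ an **$(N,Q)$-edge of colour $q$** if $Q\le q<2Q$ and there are integers $a,b$ with
$$\gcd(a,q)=1,\qquad\|t-t'-a/q\|\le N^{-2},\qquad\|x-x'-b/q\|\le N^{-1}.$$

**Proposition 6.** Let $1\le n\le N$. Suppose that each of $P,P'\subset\mathbb T^2$ has at most $n$ points, and that distinct points of the same set have first coordinates at least $1/N$ apart. If $P\times P'$ contains $nD$ edges, then
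$$D\lessapprox Q^{1/2}\big(n^{1/2}+n^{4/5}N^{-1/5}\big).$$

*Proof.* Since $D\le n$, we may assume that $D>0$ and
$$Q\le(nN)^{2/5}\le N^{4/5}.\tag{6}$$
Fix a small $\eta>0$, put $G=N^\eta$, and take $N$ large in terms of $\eta$. Write $A\preceq B$ if $A\lessapprox G^{O(1)}B$ with an absolute exponent. Since $\eta$ is arbitrary, it suffices to prove the proposition with $\preceq$.

We are done whenever $D^2\preceq nQ$. In particular, we are done whenever $D\preceq Q$.

Distinct fractions with denominators below $2Q$ differ by at least $1/(4Q^2)$. By (6), this is much larger than $N^{-2}$. So each edge has a unique colour.

For an integer $1\le k<2Q$, partition $\mathbb T$ into $\lceil N/k\rceil$ equal half-open arcs, and let $[x]_k$ be the arc containing $kx$. Similarly, let $\langle t\rangle_k$ be the arc containing $kt$ in the partition into $\lceil N^2/k\rceil$ equal arcs. Define the **line** and the **time-line** of $(z,q)$ by
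$$\ell(z,q)=(q,\langle t\rangle_q,[x]_q),\qquad\sigma(z,q)=(q,\langle t\rangle_q).$$
If $(z,z')$ is an edge of colour $q$, each of $\ell(z,q)$ and $\ell(z',q)$ determines the other up to $O(1)$ choices.

### Step 1. From edges to incidences

Apply Lemma 4 to the set of edges, with the three maps $(z,q)$, $(z',q)$ and $\ell(z,q)$. We obtain a set $E$ of $\gtrapprox nD$ edges. Let $I_0$ and $I_0'$ be the images of the first two maps, and let $\Lambda$ be the size of the image of the third.

Each of these $\Lambda$ lines carries $\approx|E|/\Lambda$ edges. A line $\ell$ carries at most $i(\ell)i'(\ell)$ edges, where $i(\ell)$ counts the elements of $I_0$ on $\ell$, and $i'(\ell)$ counts the elements of $I_0'$ on the $O(1)$ associated lines. Taking square roots, summing over $\ell$ and using Cauchy–Schwarz gives $|E|\Lambda\lessapprox|I_0||I_0'|$.

After exchanging $P$ and $P'$ if necessary, we therefore have:

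* $nD\lessapprox|I_0|^2/\Lambda$;
* $I_0$ meets $O(\Lambda)$ lines;
* each element of $I_0$ comes from $\gtrapprox nD/|I_0|$ edges.

### Step 2. Descent to a transversal scale

For each $z$ occurring in $I_0$, choose a positive integer $r=r_z$ that maximizes
$$r^\eta\,\#\{q:(z,q)\in I_0,\ r\mid q\}.$$
Keep only the pairs $(z,q)$ with $r_z\mid q$. Comparison with $r=1$ shows that at least a proportion $1/G$ is kept. By maximality, for each integer $g\ge1$, at most a proportion $g^{-\eta}$ of the colours kept at $z$ are divisible by $gr_z$.

Restrict to the points with $R\le r_z<2R$, for the dyadic $R$ that retains the most pairs. Define the **cluster** of $z$ by
$$\tau(z)=(r_z,\langle t\rangle_{r_z}).$$
Now apply Lemma 4 to the remaining pairs with the five maps below. We obtain $I\subset I_0$ with $|I|\succeq|I_0|$. The fibre sizes define positive numbers $C,\mu,c,w,m$:

| map | $z$ | $\tau$ | $\sigma$ | $(\tau,\sigma)$ | $(\tau,\ell)$ |
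|---|---|---|---|---|---|
| fibre size $\approx$ | $C$ | $\mu C$ | $cw$ | $w$ | $m$ |

From now on we consider only the points, clusters and lines occurring in $I$. Let $S(z)=\{q:(z,q)\in I\}$, and let $T$ be the number of clusters. A **block** is a fibre of $(\tau,\ell)$. We regard it as a set of $\approx m$ points with a colour attached.

Each cluster has $\approx\mu$ points and $\approx\mu C/m$ blocks. Each time-line meets $\approx c$ clusters. Also
$$|I|\approx T\mu C,\qquad T\mu\lessapprox n.$$

The following **transversality property** holds. For every $z$ and every positive multiple $q_0<2Q$ of $r_z$,
$$\gcd(q,q_0)\le Gr_z\quad\text{for at least half of the }q\in S(z).\tag{7}$$
Indeed, any other $q$ is divisible by $gr_z$ for some divisor $g>G$ of $q_0$. Lemma 4 reduced the number of colours at $z$ by a factor $\lessapprox1$. So the proportion of such $q$ in $S(z)$ is $\lessapprox G^{-\eta}=N^{-\eta^2}$.

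### Step 3. Two upper bounds for $D$

Put $\alpha=m/\mu$. We claim that
$$D\preceq Ccm,\qquad D\preceq\alpha n.\tag{8}$$

A line contains $\lessapprox cm$ elements of $I$, so $|I|\lessapprox\Lambda cm$. Hence
$$nD\preceq|I|^2/\Lambda\lessapprox|I|cm\lessapprox nCcm.$$

For the second bound, note that $\succeq nD$ edges $(z,z')$ have $(z,q)\in I$. Fix $z'$ and the cluster of $z$. This fixes $r=r_z$, and it fixes $r(t-t')$ up to an error $r/N^2$. The latter number is within $r/N^2$ of the reduced fraction $a/(q/r)$. Distinct fractions with denominators below $2Q/r$ differ by at least $r^2/(4Q^2)>3r/N^2$. So $q$ is determined, and $z$ lies in one of $O(1)$ blocks. Thus $nD\preceq nTm$, and $Tm\lessapprox\alpha n$.

### Step 4. The time variable

We claim that
$$Cc\lessapprox Q/R,\qquad c^2\preceq T.\tag{9}$$
For a cluster $\tau$, let $r_\tau$ be its value of $r_z$, and let $t_\tau$ be the time of one of its points. If $\tau$ and $\tau'$ meet a common time-line of colour $q$, then
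$$r_\tau\mid q,\qquad r_{\tau'}\mid q,\qquad\|q(t_\tau-t_{\tau'})\|\le3q/N^2.\tag{10}$$

Let $J$ be the number of triples $(\tau,\tau',q)$ with $Q\le q<2Q$ that satisfy (10). Then $J\gtrapprox TCc$. Let $T_r$ be the number of clusters with $r_\tau=r$, and put
$$\Phi_r(k)=\sum_{\tau:\,r_\tau=r}e(krt_\tau),\qquad H=\frac{N^2}{6Q}.$$
By (1) and the divisor bound,
$$J\lesssim\frac1H\sum_q\sum_{|l|\le H}\Big|\sum_{r\mid q}\Phi_r(lq/r)\Big|^2\lessapprox\frac1H\sum_r\Big(\frac QR\,T_r^2+\sum_{0<|k|\le N^2/r}|\Phi_r(k)|^2\Big).$$
For fixed $r$, the points $rt_\tau$ lie in distinct arcs of a partition into arcs of length at least $r/(2N^2)$. They split into three $r/(2N^2)$-separated families. The large sieve bounds the last inner sum by $O(N^2T_r/r)$. Since $T\le N\le H$, we get $J\lessapprox QT/R$. This proves the first bound in (9).

For the second, count the pairs $(z,q),(\tilde z,\tilde q)\in I$ that have the same cluster and satisfy $\gcd(q,\tilde q)\le Gr_z$. By (7), there are $\gtrapprox|I|\mu C\approx|I|^2/T$ of them.

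On the other hand, there are $\lessapprox(|I|/(cw))^2$ choices for the two time-lines. Fix them, and put $g=\gcd(q,\tilde q)$. There are $\lessapprox1$ choices for $r=r_z$, since $r\mid g$. Each satisfies $g/r\le G$.

Suppose that two clusters $\tau,\tau'$ with this $r$ meet both time-lines. By (10), $t_\tau-t_{\tau'}$ is within $3/N^2$ of a multiple of $1/q$ and of a multiple of $1/\tilde q$. By (6) these fractions coincide, so they are a multiple of $1/g$. Therefore $rt_\tau$ is confined to $g/r$ arcs of length $6r/N^2$. This leaves $O(G)$ clusters, each contributing $\lessapprox w^2$ pairs.

Hence $|I|^2/T\lessapprox G|I|^2/c^2$, and (9) follows.

Put $h=m/R$. Since $T\lessapprox n\alpha/m$, (8) and (9) give
$$h\succeq\frac DQ,\qquad\alpha\succeq\frac Dn,\qquad D^2\preceq C^2Rh\,\alpha n.\tag{11}$$
If $h\le1$, then $D\preceq Q$ and we are done. So assume $h>1$.

### Step 5. The space variable

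Fix a cluster $\tau$ and write $r=r_\tau$. Call an ordered pair $(\mathcal B,\tilde{\mathcal B})$ of its blocks *transversal* if their colours satisfy $\gcd(q,\tilde q)\le Gr$. By (7), the sum of $|\mathcal B\cap\tilde{\mathcal B}|$ over transversal pairs is $\gtrapprox\mu C^2$. There are $\lessapprox(\mu C/m)^2$ pairs, so Cauchy–Schwarz gives
$$\sum_{\text{transversal}}|\mathcal B\cap\tilde{\mathcal B}|^2\gtrapprox C^2m^2.$$
Hence some point $z_0=(x_0,t_0)$ of $\tau$ has the following property. Write $\mathcal B_q$ for its block of colour $q\in S(z_0)$. Then there are $\gtrapprox C^2\alpha m$ triples $(z,q,\tilde q)$ with
$$z\in\mathcal B_q\cap\mathcal B_{\tilde q},\qquad\gcd(q,\tilde q)\le Gr.$$

If $z=(x,t)\in\mathcal B_q$, then $\|q(x-x_0)\|\le q/N$. So we can choose $\varphi_q(z)\in\mathbb Q/\mathbb Z$ with
$$\|r(x-x_0)-\varphi_q(z)\|\le r/N,$$
whose reduced denominator $d_q(z)$ divides $q/r$. A given value of $\varphi_q(z)$ confines $x$ to $r$ arcs of length $2/N$. By the separation hypothesis,
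$$\varphi_q\text{ takes each value at most }3r\text{ times.}\tag{12}$$

By symmetry, at least half of our triples satisfy $d_q(z)\le d_{\tilde q}(z)$. Pigeonhole the colour $\tilde q=q_0$, and then the divisor $d=d_{q_0}(z)$ of $q_0/r$. We obtain a set $\mathcal A$ of $\gtrapprox C\alpha m$ pairs $(z,q)$ such that
$$z\in\mathcal B_q\cap\mathcal B_{q_0},\qquad\gcd(q,q_0)\le Gr,\qquad d_q(z)\le d_{q_0}(z)=d.$$
Write $\varphi_{q_0}(z)=b(z)/d$, with $b(z)\in(\mathbb Z/d\mathbb Z)^\times$. We bound $|\mathcal A|$ in two ways.

**(a) The denominator $d$ is large.** Fix $q$ and the divisor $d'=d_q(z)$ of $q/r$. Then
$$\gcd(d,d')\le G,\qquad\|d'b(z)/d\|\le2dr/N.$$
These conditions allow at most $G+4d^2r/N$ residues $b(z)$. By (12), $|\mathcal A|\lessapprox Cr(G+d^2r/N)$. Therefore
$$\alpha h\preceq1+Rd^2/N.$$
If $Rd^2\le N$, then (11) gives $D^2\preceq nQ$ and we are done. Otherwise, since $d\le2Q/R$,
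$$Q\gtrsim N^{1/2},\qquad\frac h{Rd^2}\preceq\frac1{\alpha N}\preceq\frac n{ND}.\tag{13}$$

**(b) There are few colours.** Put $L=N/(4Q)$ and $M=2Q/R$. For $(z,q)\in\mathcal A$, the integer $v=q/r\le M$ satisfies
$$\|vb(z)/d\|\le2q/N\le1/L.$$
Only $\lessapprox m$ points $z$ occur in $\mathcal A$. List them with equal values of $b(z)$ adjacent, and deal them cyclically into $3r$ classes. By (12), $b$ is injective on each class. Each class has $\lessapprox m/r+1\lesssim h$ points, and some class accounts for $\gtrapprox C\alpha h$ pairs of $\mathcal A$.

Apply Lemma 5 to the residues of this class and the set $\{q/r:q\in S(z_0)\}$. Its bound is increasing in the sizes of both sets. With $F$ as in (2), we get
$$C\alpha h\lessapprox\frac{Ch}L+\Big(\frac{MChF}L\Big)^{1/2}.$$
If the first term is the larger, then $\alpha\lessapprox Q/N$. Then $D\preceq Q$ by (11), and we are done. Otherwise
$$C\lessapprox\frac{Q^2F}{NRh\alpha^2}.\tag{14}$$

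### Step 6. Conclusion

Insert (14) in the last inequality of (11), and use $\alpha\succeq D/n$. This gives
$$D^5\preceq\frac{Q^4n^4}{N^2}\cdot\frac{F^2}{Rh}.$$
By (2),
$$\frac{F^2}{Rh}\lesssim\frac1h+\frac1L+Z+Z^{1/3},\qquad\text{where } Z=\frac{L^2h}{Rd^2}.$$
Let $D_0=Q^{1/2}n^{4/5}N^{-1/5}$. We may assume $D\ge D_0$. By (11) and (13),
$$\frac1h\preceq\frac Q{D_0},\qquad Z\preceq\frac{Nn}{Q^2D_0}\le\frac{N^{7/5}}{Q^{5/2}}.$$
Since $Q^4n^4/N^2=D_0^5\,Q^{3/2}/N$, we obtain
$$\Big(\frac D{D_0}\Big)^5\preceq\frac{Q^2}{(nN)^{4/5}}+\frac{Q^{5/2}}{N^2}+\frac{N^{2/5}}Q+\frac{Q^{2/3}}{N^{8/15}}.$$
The third term is $O(1)$ by (13). The other three are at most $1$ by (6). Thus $D\preceq D_0$. ∎

## 4. Proofs of Theorems 1 and 2

*Proof of Theorem 1.* Let $z_j=(x_j,t_j)$, $1\le j\le n$, satisfy $|u(z_j)|>\lambda$, with the $x_j$ being $1/N$-separated. Then $n\le N$. Put
$$\mathcal K(x,t)=\sum_{k\in\mathbb Z}e^{-\pi k^2/N^2}e(kx+k^2t).$$
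Choose unimodular $\omega_j$ with $\omega_ju(z_j)=|u(z_j)|$. Cauchy–Schwarz in $k$ gives
$$\lambda^2n^2\le\sum_{|k|\le N}\Big|\sum_j\omega_je(kx_j+k^2t_j)\Big|^2\lesssim\sum_{i,j}|\mathcal K(z_i-z_j)|.\tag{15}$$

By Dirichlet's theorem, write $t=a/q+\beta$ with $\gcd(a,q)=1$, $q\le N$ and $|\beta|\le1/(qN)$. Put $\zeta=N^{-2}-2i\beta$. Poisson summation gives
$$\mathcal K(x,t)=\zeta^{-1/2}\sum_{b\in\mathbb Z}\Big(\frac1q\sum_{j\bmod q}e\Big(\frac{aj^2+bj}q\Big)\Big)e^{-\pi(x-b/q)^2/\zeta}.$$
The normalized Gauss sum has modulus at most $(2/q)^{1/2}$. Let $W=N^2|\zeta|\ge1$. Then $\operatorname{Re}(1/\zeta)=N^2/W^2$ and $qW\le3N$. Hence
$$|\mathcal K(x,t)|\lesssim\frac N{(qW)^{1/2}}\exp\Big(-\frac{N^2\|qx\|^2}{q^2W^2}\Big).$$

If $\|qx\|>qW(\log N)/N$, this is $O(1)$. Such pairs contribute $O(n^2)$ to (15).

For each remaining pair, choose powers of two $Q,V$ with $Q\le q<2Q$ and $W\log N\le V<2W\log N$. There are $O(\log^2N)$ possible types $(Q,V)$. For a pair of type $(Q,V)$, the difference $(x,t)$ satisfies
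$$|\mathcal K(x,t)|\lessapprox\frac N{(QV)^{1/2}},\qquad|\beta|\le\frac{V^2}{N^2},\qquad\frac{\|qx\|}q\le\frac VN.$$
We claim that the number of pairs of this type is
$$\lessapprox(QV)^{1/2}\big(n^{3/2}+n^{9/5}N^{-1/5}\big).\tag{16}$$

If $V\ge n$, the trivial bound $n^2$ suffices. If $V<n$, the pairs are $(N/V,Q)$-edges. Partition the points into $O(V)$ sets, each with at most $n/V$ points and with $V/N$-separated first coordinates. To do this, colour the points greedily and then subdivide the classes. Apply Proposition 6 at scale $N/V$ to each pair of sets. The total is
$$\lessapprox V^2Q^{1/2}\Big((n/V)^{3/2}+(n/V)^{9/5}(N/V)^{-1/5}\Big),$$
which implies (16).

Now (15) gives
$$\lambda^2\lessapprox Nn^{-1/2}+N^{4/5}n^{-1/5}.$$
Thus $n\lessapprox N^2\lambda^{-4}+N^4\lambda^{-10}$. Taking a maximal separated subset of $\{u^*>\lambda\}$ gives the measure bound.

Finally, $u^*\le\sqrt{3N}$, so
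$$\int_{\mathbb T}(u^*)^5\lessapprox N^{3/2}+\int_{N^{3/10}}^{\sqrt{3N}}\big(N+N^3\lambda^{-6}\big)\,d\lambda\lesssim N^{3/2}.$$
This is the estimate for $p=5$. The bound $u^*\le\sqrt{3N}$ extends it to $p>5$. ∎

*Proof of Theorem 2.* The cardinality bound in Theorem 1 also holds for the supremum over $t$ and over all partial sums of $u$. Indeed, each partial sum is a sum of $O(\log N)$ pieces whose frequencies lie in dyadic intervals $\mathcal J$ of length $O(N)$. Apply Theorem 1 to every such piece, at a level comparable to $\lambda/\log N$. Then sum the bounds, using
$$\sum_{\mathcal J}\|a\mathbf 1_{\mathcal J}\|_2^p\lesssim\log N\qquad(p=4,10).$$

The case $s>1/2$ follows from absolute convergence, so let $3/10<s\le1/2$. Fix $f\in H^s$ and $\delta>0$. For dyadic $N$, let $\Omega_N$ be the set of $x$ for which
$$\sup_t\max_{M\le N}\Big|\sum_{N/2<|k|\le M}\widehat f(k)e(kx+k^2t)\Big|>N^{-\delta}.$$
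The coefficients here have $\ell^2$ norm $O_f(N^{-s})$. So $\Omega_N$ is covered by $\lessapprox_f N^{\kappa+10\delta}$ arcs of length $2/N$, where
$$\kappa=\max(2-4s,\,4-10s)<1.$$
It follows that $\limsup_N\Omega_N$ has Hausdorff dimension at most $\kappa+10\delta$.

Outside this set, the series for $u_f(x,t)$ converges uniformly in $t$. Its sum is therefore continuous in $t$, and tends as $t\to0$ to $f(x)$, defined by its Fourier series. Letting $\delta\to0$ gives $\mathfrak d(s)\le\kappa<1$. In particular, convergence holds almost everywhere.

For $s\ge1/3$ we have $\kappa=2-4s$, and equality follows from the lower bound of [EL] quoted in §1. ∎

## 5. Proof of Theorem 3

**Rational flux.** Let $\theta=p/v$ with $v\ge1$, and put $g(y)=\sum_k\widehat f(k)e((vk+p)y)$. Then $g\in H^s$ and
$$e(\theta x)\,u_f^\theta(x,t)=u_g(x/v,t/v^2).$$
So Theorem 2 applies.

**Sufficiency of $s>1/3$.** This is the argument of [MV]. Let $u$ be as in Theorem 1, and put $\tilde u(x,t)=u(x+2\theta t,t)$. Up to the factor $e(\theta^2t)$, this is the evolution with flux $\theta$.

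Bourgain's estimate [B1] states that $\|u\|_{L^6(\mathbb T^2)}\lessapprox\|a\|_2$. On $\mathbb T\times[0,1]$ it gives $\|\tilde u\|_6\lessapprox1$ and $\|\partial_t\tilde u\|_6\lessapprox_\theta N^2$. Since
$$\sup_{0\le t\le1}|\tilde u|^6\le\int_0^1\big(|\tilde u|^6+6|\tilde u|^5|\partial_t\tilde u|\big)\,dt,$$
we get $\|\sup_{0\le t\le1}|\tilde u|\|_6\lessapprox_\theta N^{1/3}$. Summing over dyadic frequency ranges gives the maximal estimate, and hence convergence, for $s>1/3$.

**Failure for $s<1/3$.** Let $\theta$ be irrational and put $\beta=1/(2\theta)$. We may assume $s\ge0$. Fix $0<\delta<1/3-s$, and let $X$ be a large denominator of a continued fraction convergent of $\beta$. Constants may depend on $\theta$ and $\delta$.

Call a positive integer $k\le X^{2-3\delta}$ *bad* if $\|k\beta\|\le2|\beta|X^{-1+\delta}$. Any $X$ consecutive multiples of $\beta$ lie, modulo $1$, within $1/X$ of $X$ distinct equally spaced points. Hence there are $O(X^{1-2\delta})$ bad integers. By the divisor bound, some integer $A\in[X,2X]$ divides none of them.

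Put $\gamma=2\theta/A$ and $H=X^{2-\delta}$. Dirichlet's theorem gives coprime $p,q$ with $1\le q\le H$ and $|q\gamma-p|\le1/H$. Then
$$|q-pA\beta|\le2|\beta|X^{-1+\delta}<1.$$
So $p\ne0$ and $|p|A\lesssim q$. The integer $|p|A$ is not bad, so it exceeds $X^{2-3\delta}$. Thus $q\gtrsim X^{2-3\delta}$. Also, the points $j\gamma$ with $1\le j\le q$ lie within $1/q$ of $jp/q$, so they are $2/q$-dense in $\mathbb T$.

Let $M=\lfloor q/20\rfloor$ and
$$f_X(x)=\frac1M\sum_{l=1}^Me(Alx).$$
At the times $j/A^2\le X^{-\delta}$, for $1\le j\le q$, we have
$$|u^\theta_{f_X}(x,j/A^2)|=\frac1M\Big|\sum_{l=1}^Me\big(l(Ax+j\gamma)\big)\Big|.$$
For every $x$, some such $j$ satisfies $\|Ax+j\gamma\|\le1/(10M)$, and then this expression is at least $1/2$. On the other hand,
$$\|f_X\|_{H^s}\lesssim(AM)^sM^{-1/2}\lesssim X^{3s-1+3\delta/2}\longrightarrow0.$$

Concatenate these finite sets of times, as $X\to\infty$, into a sequence $t_\nu\to0$. Suppose that $\sup_\nu|u_f^\theta(\cdot,t_\nu)|$ were finite almost everywhere for every $f\in H^s$. By Banach's continuity principle, it would then tend to zero in measure as $\|f\|_{H^s}\to0$. The functions $f_X$ contradict this. Hence some $f\in H^s$ satisfies $\limsup_\nu|u_f^\theta(x,t_\nu)|=\infty$ on a set of positive measure. ∎
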